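\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\bar{\overline}
\def\hat{\widehat}
\def\del{\partial}
\def\eps{\varepsilon}
\def\to{\longrightarrow}
\def\perfd{\mathrm{perfd}}
\def\ff{\operatorname{frac}}
\def\height{\operatorname{ht}}
\def\Ext{\operatorname{Ext}}
\def\Hom{\operatorname{Hom}}
\def\Tor{\operatorname{Tor}}
\def\Spec{\operatorname{Spec}}
\def\frakp{\mathfrak{p}}
\def\frakq{\mathfrak{q}}
\def\frakm{\mathfrak{m}}
\def\frakn{\mathfrak{n}}
\def\frakt{\mathfrak{t}}
\def\frakQ{\mathfrak{Q}}
\def\FF{\mathbb{F}}
\def\QQ{\mathbb{Q}}
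\def\ZZ{\mathbb{Z}}

\begin{document}
\title[Galois extensions with prescribed ramification]{Galois extensions with prescribed ramification, and big Cohen-Macaulay algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be an excellent normal local domain of mixed characteristic $p$ such that $R/pR$ is $F$-finite and $R[1/p]$ is regular. We show that the integral closure $\bar R$ of $R$ in the maximal \'etale extension of $R[1/p]$ is a balanced big Cohen-Macaulay algebra. In particular, when $R$ is regular, the ring $\bar R$ of Faltings' $p$-adic Hodge theory is faithfully flat over $R$. In prime characteristic, we show that lower local cohomology is killed by a Galois extension that is \'etale over any prescribed principal open subset of the Cohen-Macaulay locus.
\end{abstract}
\maketitle

\section{Introduction}

Write $R^+$ for an absolute integral closure of a Noetherian domain $R$. For $R$ excellent and local of prime characteristic, Hochster and Huneke \cite{HH} showed that $R^+$ is a balanced big Cohen-Macaulay algebra, meaning that every system of parameters of $R$ is regular on it. Huneke and Lyubeznik \cite{HL} showed that one module-finite extension kills all lower local cohomology, and Sannai and Singh showed that inseparability is not needed for this:

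\begin{theorem}\cite[Theorem~1.3\,(2)]{SS}
\label{thm:SS}
If a local domain $(R,\frakm)$ of prime characteristic is a quotient of a Gorenstein ring, then it has a module-finite extension domain $S$, Galois at the level of fraction fields, for which $H^i_\frakm(R)\to H^i_\frakm(S)$ vanishes whenever $i<\dim R$.
\end{theorem}

The counterpart of the Hochster-Huneke theorem in mixed characteristic is due to Bhatt:

\begin{theorem}\cite[Theorem~1.1]{Bhatt}
\label{thm:Bhatt}
If $R$ is an excellent domain and $p$ is a prime, then $R^+/p^nR^+$ is a Cohen-Macaulay $R/p^nR$-module for each $n\ge1$.
\end{theorem}

Neither theorem controls where the extensions ramify. In mixed characteristic this affects the conclusion itself. Uncontrolled ramification creates singularities in characteristic zero that no further extension can repair, and so $R^+$ is never a balanced big Cohen-Macaulay algebra in dimension at least four; see Remark~\ref{rem:trace}. One has to reduce modulo $p^n$, or complete and thereby give up integrality over $R$.

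Let $R$ be normal and let $g\in R$ be nonzero. A \emph{$g$-\'etale extension} of $R$ is a normal domain $S\subseteq R^+$, module-finite over $R$, with $S[1/g]$ \'etale over $R[1/g]$. These form a directed family that is closed under Galois closure; denote the union by $R^{+g}$. In mixed characteristic $p$, set $\bar R=R^{+p}$. Our main result is the following:

\begin{theorem}
\label{thm:main}
Let $R$ be an excellent normal domain of characteristic zero. Assume that the prime $p$ lies in the Jacobson radical of $R$, that $R/pR$ is $F$-finite, and that $R[1/p]$ is regular.
\begin{enumerate}[\,\rm(1)]
\item For each prime ideal $\frakp$ of $R$, the ring $\bar R_\frakp$ is a balanced big Cohen-Macaulay algebra for $R_\frakp$.

\item If $(R,\frakm)$ is local, there is a generically Galois $p$-\'etale extension $S$ such that $H^i_\frakm(R)\to H^i_\frakm(S)$ is zero for all $i<\dim R$.
\end{enumerate}
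\end{theorem}

Thus these rings have a balanced big Cohen-Macaulay algebra that is an \emph{integral} extension, as in characteristic $p$. The hypotheses cover all complete normal isolated singularities of mixed characteristic with perfect residue field. They also cover the $p$-adically complete smooth and semistable domains used in relative $p$-adic Hodge theory, where $\bar R$ is a basic object. For smooth $R$ with toric coordinates, the almost purity theorem of Faltings \cite{Faltings} shows that $\bar R$ is \emph{almost} flat over $R$. Shimomoto \cite{Shimomoto} used almost purity to obtain almost Cohen-Macaulay algebras when $R[1/p]$ is \'etale over a Noether normalization. Theorem~\ref{thm:main} removes the word ``almost'', and gives a version of Kunz's theorem:

\begin{corollary}
\label{cor:flat}
Let $R$ be an excellent normal domain of characteristic zero, with $p$ in its Jacobson radical and $R/pR$ $F$-finite. Then $R$ is regular if and only if $\bar R$ is faithfully flat over $R$.
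\end{corollary}

Ramification along a normal crossing divisor may also be allowed; see Corollary~\ref{cor:log}. In prime characteristic we obtain the following sharpening of Theorem~\ref{thm:SS} for normal rings:

\begin{theorem}
\label{thm:charp}
Let $(R,\frakm)$ be a normal local domain of prime characteristic that is a quotient of a Gorenstein ring, and let $g\neq0$ be any element with $R[1/g]$ Cohen-Macaulay. Then $R^{+g}$ is a balanced big Cohen-Macaulay algebra for $R$, and there is a generically Galois $g$-\'etale extension $S$ such that $H^i_\frakm(R)\to H^i_\frakm(S)$ is zero for all $i<\dim R$.
\end{theorem}

Example~\ref{ex:tower} applies Corollary~\ref{cor:flat} to Faltings' tower. Example~\ref{ex:nosmall} gives rings for which $\bar R$ is Cohen-Macaulay, while neither $R^+$ nor any module-finite extension is.

The proofs have two new ingredients. The first is a form of the equational lemma of \cite{HH,HL} that needs only \emph{approximate} roots of polynomials. Such roots exist in extensions with prescribed ramification; we find them by adding a linear term to a polynomial, a device used in \cite{Singh,SS} and in Faltings' work. The second is a finiteness statement that makes the induction of \cite{HL} available in mixed characteristic. We derive it from the almost purity theorem of Bhatt and Scholze, together with Gabber's lemma on Cartier operators. The plan of proving an almost vanishing theorem first and then exploiting Frobenius is that of \cite{Bhatt}, but we do not use Theorem~\ref{thm:Bhatt}, alterations, or the $p$-adic Riemann-Hilbert functor. The idea of varying the Noether normalization appears in earlier work on uniform annihilators, for example \cite{MSTWW}.

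\begin{remark}
\label{rem:trace}
Some hypothesis on $R[1/p]$ is needed in Theorem~\ref{thm:main}. By the trace map, a normal domain containing $\QQ$ is a pure subring of its absolute integral closure. Hence, if an excellent normal local domain $R$ has a balanced big Cohen-Macaulay algebra that is integral over it, then $R[1/p]$ is Cohen-Macaulay. The same obstruction shows that $R^+_\frakq$ is not Cohen-Macaulay if $p\notin\frakq$ and $\height\frakq\ge3$; see \cite[\S1.1]{Bhatt}. We do not settle the case in which $R[1/p]$ is Cohen-Macaulay but singular.
\end{remark}

Local rings are Noetherian, and monic polynomials have positive degree. Exponents $\eps,\delta$ are positive elements of $\ZZ[1/p]$. For a prime ideal $\frakp$ of $R$ and an $R$-module $X$, we abbreviate $H^i_{\frakp R_\frakp}(X_\frakp)$ to $H^i_\frakp(X)$.

\section{Preliminary Remarks}

\subsection{Local cohomology}
\label{subsec:lc}
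Let $B$ be an integral extension domain of a catenary Noetherian domain $R$, and suppose that $H^i_\frakp(B)=0$ for all primes $\frakp$ and all $i<\height\frakp$. Then each $B_\frakp$ is a balanced big Cohen-Macaulay $R_\frakp$-algebra, and $B$ is faithfully flat over $R$ if $R$ is regular; see \cite[Corollary~2.8 and Lemma~2.9]{Bhatt}.

Let $A$ be a Gorenstein local ring, $P$ a prime of height $h$, and $E_P$ the injective hull of $A/P$. For an arbitrary $A$-module $X$ and a finitely generated $A$-module $M$, there are natural identifications
\[
H^{h-k}_P(X)=\Tor^A_k(X,E_P)\,,\qquad H^{h-k}_P(M)=\Hom_A\big(\Ext^k_A(M,A),E_P\big)\,.
\]

\subsection{Perfectoid rings}
\label{subsec:perfd}
For the facts in this paragraph, see \cite[\S3]{BMS} and \cite[\S2.1]{CS}. Let $B$ be a $p$-torsion-free ring containing compatible roots $p^{1/p^e}$, such that Frobenius $B/p^{1/p}\to B/p$ is bijective. Then the $p$-adic completion $\hat B$ is perfectoid. The \emph{tilt} $C=\varprojlim_F B/p$ is a perfect ring, $t=(p,p^{1/p},\dots)$ is a nonzerodivisor of $C$, and $C/t=B/p$, with $t^\eps$ corresponding to $p^\eps$. Perfectoid rings are reduced, and are closed under $p$-completed tensor products. For $T$ perfectoid, the ideal $\sqrt{pT}$ is idempotent, and its formation commutes with maps of perfectoid rings. An element of a $T$-module is \emph{almost zero} if this ideal kills it. Over $\hat B$ this means that every $p^\eps$ kills it; over $C$ we use $t^\eps$ instead.

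If $U$ is an integral algebra over a perfectoid ring $T$, there is an initial perfectoid $U$-algebra $U_\perfd$ \cite[Theorem~10.11]{BS}. For $g\in T$, the map $T\to(T/gT)_\perfd$ is surjective \cite[Theorem~7.4]{BS}. Its kernel $(g)_\perfd$ is idempotent modulo $p$, and lies in $\sqrt{pT}$ if $g\in pT$. We use almost purity in the following form:

\begin{theorem}
\label{thm:purity}
Let $T$ be a perfectoid ring and $U$ a $T$-algebra.
\begin{enumerate}[\,\rm(1)]
\item Suppose $U$ is finite and finitely presented, and is \'etale after inverting $g\in T$. For each $a\in(g)_\perfd$, multiplication by $a$ on $U_\perfd/p$ factors through a finite free $T/p$-module.

\item Suppose $U$ is a filtered colimit of finite, finitely presented $T$-algebras that are \'etale and faithfully flat after inverting $p$. Then $U_\perfd/p$ is almost faithfully flat over $T/p$.
\end{enumerate}
\end{theorem}

Part (1) is the almost finite projectivity in \cite[Theorem~10.9]{BS}. Part (2) follows by taking colimits from the case $g=p$, which is the classical theorem of \cite[Theorem~7.9]{Scholze} and \cite[Theorem~5.5.9]{KL}; see \cite{GR} for almost ring theory. In the situation of (2), an element of a $T/p$-module is almost zero if and only if it becomes almost zero after extending scalars to $U_\perfd/p$.

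\subsection{Frobenius and Cartier operators}
\label{subsec:cartier}
Over a ring $C$ of characteristic $p$, a \emph{monic Frobenius operator} is an expression
\[
\Theta=F^r+c_1F^{r-1}+\dots+c_r\qquad(r\ge1,\ c_i\in C)\,.
\]
If a Noetherian module carries a Frobenius action, each of its elements $v$ is killed by such an operator, since the submodules generated by $v,Fv,\dots,F^rv$ stabilize.

A \emph{Cartier operator} on a module $N$ is an additive map $\kappa\colon N\to N$ with $\kappa(a^pv)=a\kappa(v)$. Gabber's lemma states that, if $N$ is finitely generated over an $F$-finite Noetherian ring, then the descending chain $\kappa^e(N)$ stabilizes; see \cite[Lemma~13.1]{Gabber} or \cite[Proposition~2.14]{BB}.

\section{Proofs}

We begin with two lemmas that serve in both characteristics.

\begin{lemma}
\label{lem:equational}
Let $C$ be a ring of characteristic $p$, and $t\in C$ a nonzerodivisor. Assume that
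\begin{enumerate}[\,\rm(a)]
\item for every $m$, each monic polynomial over $C$ has a root modulo $t^m$;
\item for every $h\in C$, the ring $C[1/h]$ is integrally closed in $C[1/ht]$.
\end{enumerate}
Then each monic Frobenius operator $\Theta$ acts bijectively on the \v Cech cohomology modules $H^i_{(y_1,\dots,y_n)}(C[1/t]/C)$, for all $i$ and all $y_1,\dots,y_n\in C$.
\end{lemma}

\begin{proof}
The terms of the \v Cech complex are sums of modules $C[1/ht]/C[1/h]$, and $\Theta$ commutes with the differentials. It therefore suffices to prove that $\Theta$ is bijective on such a module. Injectivity is immediate from (b). For surjectivity, take an element $a/s$ with $a\in C$ and $s=(ht)^m$, and put $q=p^r$. The expression
\[
s^q\Big(\Theta\big(\frac ws\big)-\frac as\Big)=w^q+\sum_{i=1}^rc_is^{q-q/p^i}w^{q/p^i}-as^{q-1}
\]
is a monic polynomial in $w$ over $C$. By (a), it lies in $t^{mq}C$ for some $w\in C$. Then $\Theta(w/s)-a/s$ belongs to $C[1/h]$.
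\end{proof}

The next lemma isolates the duality argument of \cite{HL}.

\begin{lemma}
\label{lem:support}
Let $A$ be a Gorenstein local ring. Let $M\to M_\lambda$ be compatible maps from a finitely generated module to a direct system of finitely generated modules, with limit $M_\infty$. Let $X$ be a quotient of $\Ext^k_A(M,A)$, and let $Y_\lambda$ be the image of $\Ext^k_A(M_\lambda,A)$ in $X$. For a prime $P$ of height $h$, set
\[
L(P)=\Hom_A(X,E_P)\ \subseteq\ H^{h-k}_P(M)\,.
\]
The image of $L(P)$ in $H^{h-k}_P(M_\lambda)$ is $\Hom_A(Y_\lambda,E_P)$. Moreover, there is a $\lambda$ such that, for each minimal prime $P$ of $Y_\lambda$, the image of $L(P)$ in $H^{h-k}_P(M_\infty)$ is nonzero and has finite length over $A_P$.
\end{lemma}

\begin{proof}
The first assertion is local duality. The modules $Y_\lambda$ decrease with $\lambda$; choose $\lambda$ so that the support of $Y_\lambda$ is minimal. If $P$ is a minimal prime of $Y_\lambda$, then $\Hom_A(Y_\lambda,E_P)$ has finite length over $A_P$. If it mapped to zero in the limit, it would do so at some stage $\mu\ge\lambda$. Then $(Y_\mu)_P=0$, contrary to the choice of $\lambda$.
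\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:charp}]
Set $B=R^{+g}$. For a monic $f\in B[T]$, the monic polynomial $f^p-g^{pm}T$ has derivative $-g^{pm}$, and so has a root $\theta$ in $B$. Since $B$ is normal and $(f(\theta)/g^m)^p=\theta$, we get $f(\theta)\in g^mB$. Clearing denominators, we see that each localization $B_\frakp$ satisfies (a) of Lemma~\ref{lem:equational} with $t=g$. It satisfies (b) by normality. If $g\in\frakp$, then $H^j_\frakp(B)=H^{j-1}_\frakp(B[1/g]/B)$, so monic Frobenius operators over $R_\frakp$ are bijective on $H^j_\frakp(B)$.

Write $R$ as a quotient of a Gorenstein local ring $A$. Fix a $g$-\'etale extension $S$ and an integer $k>\dim A-\dim R$. Apply Lemma~\ref{lem:support} to $M=S$, to the system of $g$-\'etale extensions containing $S$, and to $X=\Ext^k_A(S,A)$. Suppose the resulting module $Y_\lambda$ is nonzero. Let $P$ be one of its minimal primes, and put $\frakp=PR$ and $j=\height P-k$. Then $j<\height\frakp$, and the image $V$ of $H^j_\frakp(S)$ in $H^j_\frakp(B)$ is nonzero and of finite length.

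If $g\notin\frakp$, then $S_\frakp$ is free over the Cohen-Macaulay ring $R_\frakp$, and $V=0$. So $g\in\frakp$. But $V$ is stable under Frobenius, so each of its elements is killed by a monic Frobenius operator, and again $V=0$. This contradiction shows that $Y_\lambda=0$.

By local duality, one $g$-\'etale extension of $S$ kills $H^j_\frakp(S)$ for all $\frakp$ and all $j<\height\frakp$. Taking $S=R$ and passing to a Galois closure gives the second assertion. Letting $S$ vary gives the first, by Section~\ref{subsec:lc}.
\end{proof}

We turn to mixed characteristic. Let $R$ be a normal Noetherian domain of characteristic zero. Call an $R$-subalgebra $B$ of $R^+$ \emph{admissible} if it is a directed union of $p$-\'etale extensions, it contains compatible roots $p^{1/p^e}$, and each monic polynomial over $B$ has a root modulo $p$. Admissibility is preserved by localizing at a prime ideal of $R$ containing $p$. For admissible $B$, Frobenius induces isomorphisms
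\[
B/p^{\eps/p}\to B/p^\eps\qquad(\eps\le1)\,.
\]
Indeed, these maps are injective by normality, and surjective because $T^p-a$ has a root modulo $p$. In particular, $\hat B$ is perfectoid.

\begin{lemma}
\label{lem:admissible}
\begin{enumerate}[\,\rm(1)]
\item If $p$ lies in the Jacobson radical of $R$, then $\bar R$ is admissible.
\item The tilt $(C,t)$ of an admissible algebra $B$ satisfies the hypotheses of Lemma~\ref{lem:equational}.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Clearly $\bar R$ contains the $p$-power roots of $p$. For $a\in\bar R$ and monic $f\in\bar R[T]$, consider the monic polynomials
\[
T^{p^2}-pT-a\qquad\text{ and }\qquad f^{p^2}-pT\,.
\]
Each has derivative of the form $-p(1-pu)$, and $p$ lies in the Jacobson radical of every integral $R$-algebra. So each defines a finite \'etale algebra over $\bar R[1/p]$, and has its roots in $\bar R$. The first polynomial shows that Frobenius is surjective on $\bar R/p$; by normality, $\bar R/p^{1/p^2}\cong\bar R/p$ as rings. A root $\theta$ of the second satisfies $f(\theta)\in p^{1/p^2}\bar R$. Thus every monic polynomial over $\bar R/p^{1/p^2}$ has a root, and the same holds for the isomorphic ring $\bar R/p$.

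(2) Condition (a) holds since $C/t^{p^e}\cong C/t\cong B/p$ as rings. For (b), let $z\in C[1/ht]$ be integral over $C[1/h]$. There is an $m$ with $t^mz^{p^e}\in C[1/h]$ for all $e$. As $C[1/h]$ is perfect, $t^\eps z\in C[1/h]$ for all $\eps$. So $tz$ has almost zero image in $C[1/h]/t=B[1/b]/p$, where $b\in B$ lifts the class of $h$. Now $B[1/b]$ is a union of module-finite extensions of a normal Noetherian domain, all of them normal. Checking on discrete valuations, we see that $B[1/b]/p$ has no nonzero almost zero element. Hence $z\in C[1/h]$.
\end{proof}

To make almost purity available along the whole generic fiber, we need several Noether normalizations. It is important that they agree modulo $p$.

\begin{lemma}
\label{lem:noether}
Let $\Lambda$ be a complete local domain of mixed characteristic and dimension $n+1$, with $\Lambda[1/p]$ regular. Let $W\subseteq\Lambda$ be a Cohen ring, and set $A=W[[X_1,\dots,X_n]]$. There exist finite injective $W$-algebra maps $\rho_1,\dots,\rho_s\colon A\to\Lambda$, all congruent modulo $p$, and elements $g_1,\dots,g_s\in pA$, such that $\rho_j$ is \'etale after inverting $g_j$, and the ideal $(\rho_1(g_1),\dots,\rho_s(g_s))$ contains a power of $p$.
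\end{lemma}

\begin{proof}
Choose generators $p,x_1,\dots,x_m$ of the maximal ideal such that $p,x_1,\dots,x_n$ is a system of parameters. For an $n\times m$ matrix $c$ over $p\ZZ_p$, define
\[
\rho_c(X_i)=x_i+p\sum_lc_{il}x_l\,.
\]
These maps are finite and injective, and agree modulo $p$. They are flat after inverting $p$, since $\Lambda[1/p]$ is Cohen-Macaulay. By quasi-compactness, it suffices to find, for each maximal ideal $\frakq$ of $\Lambda[1/p]$, a matrix $c$ such that the entire fiber of $\rho_c$ over $\rho_c^{-1}(\frakq)$ is \'etale.

The domain $V=\Lambda/(\frakq\cap\Lambda)$ has dimension one, and is finite over $W$. Let $a_l\in V$ be the image of $x_l$. Put $\Lambda_V=\Lambda\otimes_WV$; the elements $x_l-a_l$ generate the kernel $I$ of $\Lambda_V\to V$. With $Z=(Z_{il})$ a matrix of indeterminates, set
\[
f_i=(x_i-a_i)+p\sum_lZ_{il}(x_l-a_l)\,,\qquad G=\Lambda_V[[Z]]/(f_1,\dots,f_n)\,.
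\]
Then $G$ is finite over $V[[Z]]$. We claim that its generic fiber is reduced.

Let $\frakQ$ be a prime of $\Lambda_V[[Z]]$ that contains the $f_i$ and meets $V[[Z]]$ in zero. The ring $\Lambda_V[[Z]]_\frakQ$ is regular, because $\Lambda_V[1/p]$ is regular and $\Lambda_V$ is excellent. If some $x_l-a_l$ is not in $\frakQ$, the derivations $\del/\del Z_{il}$ show that the $f_i$ are part of a regular system of parameters. Then $G_\frakQ$ is regular and Artinian, hence a field. Otherwise $\frakQ=I\Lambda_V[[Z]]$. The cotangent space at $\frakQ$ is then $I/I^2\otimes_V\ff(V[[Z]])$, which has dimension at most $n$. The $f_i$ are $n$ linear combinations of its generators $x_l-a_l$, with coefficients algebraically independent over $\ff(V)$. So they span it, and $G_\frakQ$ is again a field. This proves the claim.

As we are in characteristic zero, the module of differentials of $G$ over $V[[Z]]$ is killed by a nonzero $\Delta\in V[[Z]]$. Choose $c$ with $\Delta(c)\neq0$. Setting $Z=c$ in $G$ gives $\Lambda\otimes_{A,\rho_c}V$, which is therefore \'etale over $V$ after inverting $p$. This is the required condition.
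\end{proof}

The following notation is in force through Proposition~\ref{prop:vanishing}. The ring $(R,\frakm)$ is local of dimension $n+1$ and satisfies the hypotheses of Theorem~\ref{thm:main}, and $B$ is an admissible $R$-algebra. The completion $\Lambda$ of $R$ is a normal domain with $\Lambda[1/p]$ regular; take $A$, $\rho_j$, $g_j$ as in Lemma~\ref{lem:noether}. Set $A_0=A/pA$, with maximal ideal $\frakn$. All the $\rho_j$ induce the same map $A_0\to\Lambda/p$. Finally, set
\[
D=B\otimes_R\Lambda\,,\qquad D_\eps=D/p^\eps D\,,\qquad D_0=\varinjlim_{\eps\to0}D_\eps\,.
\]
Frobenius induces isomorphisms $D_{\eps/p}\to D_\eps$ for $\eps\le1$. Injectivity holds since $D$ is normal, by excellence of $R$. Surjectivity holds since $R/p$ is $F$-finite, so that $\Lambda/p$ is generated over $R/p$ by $p$-th powers. Thus $\hat D$ is perfectoid.

\begin{lemma}
\label{lem:ascent}
View $\Lambda$ as an $A$-algebra via $\rho_1$. Let $P$ be a prime of $A$, let $X$ be an $R$-module, and let $c$ be an integer. Suppose $H^i_\frakq(X)=0$ for $i<\height\frakq-c$, whenever $\frakq$ is the contraction to $R$ of a prime of $\Lambda$ over $P$. Then $H^i_P(X\otimes_R\Lambda)=0$ for $i<\height P-c$.
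\end{lemma}

\begin{proof}
The module in question is the direct sum of the $H^i_\frakQ(X\otimes_R\Lambda)$ over the primes $\frakQ$ of $\Lambda$ above $P$, and these have the same height as $P$. Put $\frakq=\frakQ\cap R$. The map $R_\frakq\to\Lambda_\frakQ$ is flat, with Cohen-Macaulay closed fiber of dimension $f=\height\frakQ-\height\frakq$. Since $H^b_\frakq(X)$ is a directed union of $R_\frakq$-modules of finite length, $H^a_\frakQ(H^b_\frakq(X)\otimes_R\Lambda)$ vanishes for $a\neq f$. Hence $H^i_\frakQ(X\otimes_R\Lambda)=H^f_\frakQ(H^{i-f}_\frakq(X)\otimes_R\Lambda)$, and the assertion follows.
\end{proof}

Part (2) of the next proposition says that almost vanishing in $D_1$ is detected, up to a small error, by one map of finitely generated modules.

\begin{proposition}
\label{prop:approx}
\begin{enumerate}[\,\rm(1)]
\item For each $A_0$-module $E$ and each $i>0$, the module $\Tor_i^{A_0}(D_1,E)$ is almost zero.

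\item Let $S\subseteq B$ be a $p$-\'etale extension, and set $M=(S\otimes_R\Lambda)/p$. There is an $A_0$-linear map $\psi\colon M\to A_0^r$ with the following property. For every $A_0$-module $E$ and every $\eta\in M\otimes_{A_0}E$, with image $\eta_1\in D_1\otimes_{A_0}E$,
\[
\eta_1\text{ is almost zero}\ \Longrightarrow\ (\psi\otimes1)(\eta)=0\ \Longrightarrow\ p^{1/p}\eta_1\text{ is almost zero}\,.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Choose units of $A$ lifting a $p$-basis of $A_0$, namely the elements $1+X_i$ and lifts of a $p$-basis of the residue field. Let $A_\infty$ be obtained from $A$ by formally adjoining compatible $p$-power roots of these units and of $p$. Then $\hat A_\infty$ is perfectoid, and $A_\infty/p$ is free over $A_0$. Also, $A_\infty$ is a union of finite free $A$-algebras that are \'etale after inverting $p$. Let $J_j$ be the ideal $(g_j)_\perfd$ of $\hat A_\infty$.

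Put $\Lambda_j=\Lambda\otimes_{A,\rho_j}A_\infty$. Let $T_j$ and $\Omega$ be the initial perfectoid algebras over
\[
S\otimes_R\Lambda_j\qquad\text{ and }\qquad D\otimes_\Lambda\Lambda_1\otimes_\Lambda\dots\otimes_\Lambda\Lambda_s\,,
\]
respectively. They exist because these rings are integral over $A_\infty$ and over $D$. The second ring is a filtered colimit of algebras as in Theorem~\ref{thm:purity}\,(2), both over the first ring and over $D$. Extending scalars to $T_j$ and to $\hat D$, we conclude that
\begin{equation}
\label{eq:ff}
T_j/p\to\Omega/p\quad\text{ and }\quad D_1\to\Omega/p\quad\text{ are almost faithfully flat.}
\end{equation}
Since $S\otimes_R\Lambda$ is finite over $A$ via $\rho_j$, and \'etale after inverting $g_j$, Theorem~\ref{thm:purity}\,(1) shows that multiplication by each $a\in J_j$ factors as
\begin{equation}
\label{eq:factor}
T_j/p\xrightarrow{\ \alpha_a\ }(A_\infty/p)^{r_a}\to T_j/p\,.
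\end{equation}
All of these maps are $A_0$-linear, and the $A_0$-structures on $M$, $D_1$, and $\Omega/p$ do not depend on $j$.

Write $J_j\Omega$ for the expansion of $J_j$ through the $j$-th copy of $\hat A_\infty$. The ring $\Omega/(p\Omega+\sum_jJ_j\Omega)$ is the reduction modulo $p$ of a completed tensor product of perfectoid rings. In that tensor product each $\rho_j(g_j)$ vanishes, so $p$ is nilpotent, and hence zero. The quotient is therefore perfectoid and reduced, which gives
\begin{equation}
\label{eq:partition}
\sqrt{p\Omega}\ \subseteq\ p\Omega+\sum_jJ_j\Omega\,.
\end{equation}

(1) By~\eqref{eq:factor}, the ideal $J_j$ kills $\Tor_i^{A_0}(T_j/p,E)$. By~\eqref{eq:ff}, the module $\Tor_i^{A_0}(\Omega/p,E)$ is killed by $J_j\sqrt{p\Omega}$. It is then killed by $J_j^2$, and hence by $J_j$. So it is almost zero, by~\eqref{eq:partition}. Now descend to $D_1$ using~\eqref{eq:ff}.

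(2) By~\eqref{eq:partition} and idempotence, we may write $p^{1/p}$ in $\Omega/p$ as a finite sum of terms $\omega ab$, where $\omega\in\Omega$, and $a,b\in J_j$ for some $j$ depending on the term. To each term attach the composite
\[
M\to T_j/p\xrightarrow{\ b\ }T_j/p\xrightarrow{\ \alpha_a\ }(A_\infty/p)^{r_a}\,.
\]
Together these map $M$ to a free $A_0$-module, and so to a direct summand $A_0^r$ of finite rank. Call the resulting map $\psi$.

If $\eta_1$ is almost zero, then by~\eqref{eq:ff} so is the image of $\eta$ in $(T_j/p)\otimes E$. Each $b$ kills this image, so $(\psi\otimes1)(\eta)=0$. Next, if $(\psi\otimes1)(\eta)=0$, then each $ab$ kills the image of $\eta$ in $(\Omega/p)\otimes E$, and so does $p^{1/p}$. By~\eqref{eq:ff}, the element $p^{1/p}\eta_1$ is almost zero.
\end{proof}

\begin{proposition}
\label{prop:vanishing}
One has $H^i_\frakm(B/pB)=0$ for all $i<n$.
\end{proposition}

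\begin{proof}
We use induction on $n$, the case $n=0$ being empty. Below, $P$ denotes a prime of $A_0$, and $h$ its height. Proposition~\ref{prop:approx}\,(1), with $E=E_P$, gives the first of the following statements. The second comes from the inductive hypothesis for the pairs $(R_\frakq,B_\frakq)$, and Lemma~\ref{lem:ascent} with $c=1$.
\begin{equation}
\label{eq:low}
\text{For $i<h$, the module $H^i_P(D_1)$ is almost zero; it is zero if $P\neq\frakn$.}
\end{equation}
By the Frobenius isomorphisms, the same holds for each $D_{1/p^e}$.

\smallskip
\emph{Step 1: Almost kernels.} Fix a $p$-\'etale extension $S\subseteq B$, and take $M$ and $\psi$ as in Proposition~\ref{prop:approx}. For $\eta\in H^h_P(M)=M\otimes_{A_0}E_P$ and $\eps\le1$, let $\eta_\eps$ be its image in $H^h_P(D_\eps)$. Define
\[
K_\eps(P)=\{\eta\mid\eta_\eps\text{ is almost zero}\}\,,\qquad K(P)=\bigcup_\eps K_\eps(P)\,.
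\]
These are $M$-submodules, and $K_\eps(P)$ increases as $\eps$ decreases. The Frobenius isomorphism $D_{\eps/p}\to D_\eps$ carries $\eta_{\eps/p}$ to $(F\eta)_\eps$, so
\begin{equation}
\label{eq:frob}
F^{-1}\big(K_\eps(P)\big)=K_{\eps/p}(P)\,.
\end{equation}
In particular, $K(P)$ is stable under Frobenius.

For $\delta=1/p^e<\eps$, multiplication by $p^\delta$ embeds $D_{\eps-\delta}$ in $D_\eps$, with cokernel $D_\delta$. This gives an exact sequence
\[
H^{h-1}_P(D_\delta)\to H^h_P(D_{\eps-\delta})\to H^h_P(D_\eps)\,,
\]
in which $\eta_{\eps-\delta}$ maps to $p^\delta\eta_\eps$. We draw two conclusions using~\eqref{eq:low}. First, if $P\neq\frakn$ and $\eta\in K_\eps(P)$, then $\eta_{\eps-\delta}=0$. Thus
\begin{equation}
\label{eq:dies}
K(P)\text{ maps to zero in }H^h_P(D_0)\text{ for }P\neq\frakn\,.
\end{equation}
Second, for any $P$, if $p^{1/p}\eta_1$ is almost zero, then $\eta\in K_{1-1/p}(P)\subseteq K_{1/p}(P)$. So Proposition~\ref{prop:approx}\,(2) yields
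\begin{equation}
\label{eq:sandwich}
K_1(P)\ \subseteq\ \ker(\psi\otimes E_P)\ \subseteq\ K_{1/p}(P)\,.
\end{equation}

\smallskip
\emph{Step 2: The modules $K(P)$ are dual to a single finitely generated module.} Put $M^*=\Hom_{A_0}(M,A_0)$. For a submodule $N\subseteq M^*$, let
\[
N^\perp(P)=\Hom_{A_0}(M^*/N,E_P)\ \subseteq\ H^h_P(M)\,;
\]
these are the elements killed by every $\varphi\in N$. Let $\Phi$ generate $\Hom_{A_0}(F_*A_0,A_0)$ over $F_*A_0$, and define a Cartier operator on $M^*$ by $\kappa(\varphi)=\Phi\circ\varphi\circ F$.

The $A_0$-module $F_*A_0$ is finite free, and its linear functionals are the maps $x\mapsto\Phi(ax)$ for $a\in A_0$. Hence $\varphi$ kills $F\eta$ if and only if $\kappa(a\varphi)$ kills $\eta$ for all $a\in A_0$. In other words,
\[
(\kappa N)^\perp(P)=F^{-1}\big(N^\perp(P)\big)\,.
\]
Now let $N$ be generated by the components of $\psi$. By~\eqref{eq:frob} and~\eqref{eq:sandwich},
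\[
K_{1/p^e}(P)\ \subseteq\ (\kappa^eN)^\perp(P)\ \subseteq\ K_{1/p^{e+1}}(P)\qquad\text{ for all $e\ge0$ and all $P$.}
\]
In particular $N^\perp(\frakn)\subseteq(\kappa N)^\perp(\frakn)$, and Matlis duality gives $\kappa N\subseteq N$. By Gabber's lemma, the chain $\kappa^eN$ stabilizes at a submodule $N_\infty$. Consequently
\[
K(P)=\Hom_{A_0}(M^*/N_\infty,E_P)\qquad\text{ for every }P\,.
\]

\smallskip
\emph{Step 3: Finite length.} Set
\[
L^0(P)=K(P)\,,\qquad L^k(P)=H^{h-k}_P(M)\quad\text{ for }k\ge1\,.
\]
Apply Lemma~\ref{lem:support} over $A_0$ to the system of module-finite $A_0$-subalgebras of $D_0$ containing the image of $M$. Take $X=M^*/N_\infty$ if $k=0$, and $X=\Ext^k_{A_0}(M,A_0)$ if $k\ge1$. For $P\neq\frakn$, the module $L^k(P)$ maps to zero in $H^{h-k}_P(D_0)$, by~\eqref{eq:dies} and~\eqref{eq:low}. So the module $Y_\lambda$ given by the lemma is supported at $\frakn$.

It follows that the image of $L^k(\frakn)$ in $H^{n-k}_\frakn(D_0)$ has finite length over $A_0$. This image is a Frobenius-stable $\Lambda$-submodule, so it has finite length over $R$ as well. Therefore each of its elements is killed by a monic Frobenius operator with coefficients in $R/p$.

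\smallskip
\emph{Step 4: The tilt.} Let $(C,t)$ be the tilt of $B$, and let $\frakt=\bigcup_\eps t^\eps C$. Lift a system of parameters of $R/p$ to $C$, and write $H^i$ for \v Cech cohomology with respect to the lifts. Then
\[
H^i(C/t^\eps)=H^i_\frakm(B/p^\eps)=H^i_\frakn(D_\eps)\quad\text{ for }\eps\le1\,,\qquad H^i(C/\frakt)=H^i_\frakn(D_0)\,.
\]
Put $Q=C[1/t]/C$. Multiplication by $t$ on $Q$ is surjective, with kernel isomorphic to $C/t$. So it suffices to prove that $H^i(Q)=0$ for $i<n$.

Since $Q$ is a union of successive extensions of $C/t$, statement~\eqref{eq:low} shows that $H^i(Q)$ is almost zero for $i<n$. Consider the Frobenius-equivariant exact sequence
\[
0\to C/\frakt\to C[1/t]/\frakt\to Q\to0\,.
\]
Its middle term is the direct limit of the modules $C[1/t]/t^\eps C\cong Q$, with transition maps given by positive powers of $t$. Hence $H^i(C[1/t]/\frakt)=0$ for $i<n$, and the connecting map
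\[
\del\colon H^i(Q)\to H^{i+1}(C/\frakt)
\]
is injective for $i<n$.

Let $\xi\in H^i(Q)$ with $i<n$. The class $\del\xi$ comes from $H^{i+1}(C/t^{1/p^e})$ for some $e$. Frobenius is bijective on $H^i(Q)$, so we may replace $\xi$ by $F^e\xi$, and assume that $\del\xi$ comes from $H^{i+1}(C/t)$. For a suitable choice of $S$ in Step~1, it is then the image of an element $\eta\in H^{i+1}_\frakn(M)$.

We claim that $\eta\in L^{n-i-1}(\frakn)$. This is automatic unless $i+1=n$. In that case, since $\del\xi$ vanishes in $H^n(C[1/t]/\frakt)$, the class $\eta_\eps$ vanishes in $H^n(C[1/t]/t^\eps C)$ for some $\eps\le1$. So $\eta_\eps$ comes from $H^{n-1}(Q)$, and is almost zero. Thus $\eta\in K(\frakn)$, as claimed.

By Step~3, a monic Frobenius operator over $R/p$ kills $\del\xi$. Lift its coefficients to $C$ to obtain an operator $\Theta$. Then $\del(\Theta\xi)=0$, and so $\Theta\xi=0$. Lemmas~\ref{lem:equational} and~\ref{lem:admissible}\,(2) now give $\xi=0$.
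\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) By Section~\ref{subsec:lc}, we need only show that $H^i_\frakp(\bar R)=0$ for $i<\height\frakp$. If $p\notin\frakp$, this holds because $\bar R_\frakp$ is flat over the regular ring $R_\frakp$. If $p\in\frakp$, then $\bar R_\frakp$ is admissible over $R_\frakp$, and Proposition~\ref{prop:vanishing} gives $H^{i-1}_\frakp(\bar R/p)=0$. So $p$ acts injectively on $H^i_\frakp(\bar R)$. Each element of this module is killed by a power of $p$, so the module is zero.

(2) Use the earlier notation, with $B=\bar R$. By (1) and Lemma~\ref{lem:ascent}, we have $H^i_P(D)=0$ for all primes $P$ of $A$ and all $i<\height P$. For $k\ge1$, apply Lemma~\ref{lem:support} to $M=\Lambda$, to the system of rings $S\otimes_R\Lambda$, and to $X=\Ext^k_A(\Lambda,A)$. The resulting $Y_\lambda$ has no minimal prime, so it is zero. Thus some $p$-\'etale extension kills $H^{n+1-k}_\frakm(R)$. Take the Galois closure of the compositum of these extensions for $1\le k\le n+1$.
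\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flat}]
If $R$ is regular, then $\bar R$ is faithfully flat by the preceding proof and Section~\ref{subsec:lc}. Conversely, if $\bar R$ is faithfully flat, so is its $p$-adic completion, by \cite[Proposition~5.1]{BhattDSC}. This completion is perfectoid, by Lemma~\ref{lem:admissible}\,(1). A Noetherian ring with $p$ in its Jacobson radical that has a faithfully flat perfectoid algebra is regular \cite[Theorem~4.7]{BIM}.
\end{proof}

\begin{corollary}
\label{cor:log}
Let $R$ be as in Theorem~\ref{thm:main}. Let $h_1,\dots,h_r$ be nonzero elements of $R$ such that, at each prime of $R[1/p]$, those $h_i$ that lie in the prime are part of a regular system of parameters. Set $g=ph_1\cdots h_r$. Then $(R^{+g})_\frakp$ is a balanced big Cohen-Macaulay $R_\frakp$-algebra for each prime $\frakp$.
\end{corollary}

\begin{proof}
Choose compatible roots of the $h_i$, and let $R_m$ be the normalization of $R[h_1^{1/m},\dots,h_r^{1/m}]$. Then $R_m[1/p]$ is regular, so Theorem~\ref{thm:main} applies to $R_m$. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, the ring $R^{+g}$ is the directed union of the rings $\bar{R_m}$. Local cohomology commutes with this union.
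\end{proof}

Proposition~\ref{prop:vanishing} applies to every admissible algebra. So, in Theorem~\ref{thm:main}, it is enough to use the extensions obtained by repeatedly normalizing, and adjoining $p$-power roots of $p$ and roots of the two kinds of polynomials in the proof of Lemma~\ref{lem:admissible}. This bears on \cite[Question~1.5]{Bhatt}, which asks for explicit constructions of covers that kill cohomology.

\section{Some rings with regular generic fiber}

For the tower used by Faltings, almost flatness becomes flatness in the limit.

\begin{example}
\label{ex:tower}
Let $R$ be the $p$-adic completion of $\ZZ_p[T_1^{\pm1},\dots,T_n^{\pm1}]$, and set
\[
R_e=R\big[\zeta_{p^e},T_1^{1/p^e},\dots,T_n^{1/p^e}\big]\,,\qquad R_\infty=\bigcup_eR_e\,.
\]
Each $R_e$ is a regular $p$-\'etale extension of $R$, so $\bar{R_e}=\bar R$. By Corollary~\ref{cor:flat}, the ring $\bar R$ is faithfully flat over each $R_e$. Hence it is faithfully flat over $R_\infty$.
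\end{example}

The infinite union in Theorem~\ref{thm:main} cannot in general be replaced by a finite extension. We deduce this from Bhatt's theorem \cite{BhattSmall}, which generalizes \cite[Example~5.3]{SS}: if $Z$ is a polarized projective variety over a perfect field of characteristic $p$, and the slope $<1$ part of $H^i_{\mathrm{rig}}(Z)$ is nonzero for some $0<i<\dim Z$, then the completed section ring of $Z$ has no module-finite Cohen-Macaulay extension.

\begin{example}
\label{ex:nosmall}
Let $\mathcal X$ be a product of $n\ge3$ elliptic curves over $W=W(\bar\FF_p)$, with special fiber $X$. Take a very ample line bundle $\mathcal L$, and a section $f$ of $\mathcal L$ whose zero scheme is smooth over $W$. Let $Z\subset X$ be the special fiber of this zero scheme. Set
\[
\Gamma=\bigoplus_{m\ge0}H^0(\mathcal X,\mathcal L^m)\,,
\]
and let $R$ be the completion of $\Gamma/(f-p)$ at the ideal $(p)+\Gamma_{>0}$.

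The ring $\Gamma/p$ is the section ring of $X$, which has depth two since $H^1(X,\mathcal O_X)\neq0$. So $R$ has depth two and dimension $n+1\ge4$. Away from $V(\Gamma_{>0})$, the function $f$ defines a smooth map from $\Spec\Gamma$ to $\mathbb A^1_W$. Hence $R$ has an isolated singularity, and is normal. Theorem~\ref{thm:main} shows that $\bar R$ is a balanced big Cohen-Macaulay $R$-algebra. By Remark~\ref{rem:trace}, the ring $R^+$ is not.

Suppose $S$ is a module-finite Cohen-Macaulay extension of $R$; we may assume that $S$ is local. Then $S/p$ is Cohen-Macaulay of dimension $n$, so it is the ring of functions on its punctured spectrum. The punctured spectrum of $R/p$ is that of the completed section ring of $Z$. It follows that $S/p$ is a module-finite Cohen-Macaulay extension of the latter ring. But $\dim Z\ge2$, and the first crystalline cohomology of $Z$ is rationally that of the abelian variety $X$, which has slopes less than one. This contradicts Bhatt's theorem.
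\end{example}

\end{document}
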